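\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{quest}[theorem]{Question}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Euler tours in complete hypergraphs of almost every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complete $k$-graph on $n$ vertices has a tight Euler tour whenever $n$ divides $\binom nk$ and $(\log n)^C\le k\le n-(\log n)^C$, where $C$ is an absolute constant. Equivalently, the $k$-subsets of an $n$-set have a universal cycle. Chung, Diaconis, and Graham conjectured this for fixed $k$, a case settled by Glock, Joos, K\"uhn, and Osthus, and it is known to fail for $k=n-2$. In the same range we find the exact length of a longest tour, with no divisibility assumption.
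\end{abstract}
\maketitle

\section{Introduction}

\subsection{Euler tours}
A \emph{tour} in a $k$-uniform hypergraph, or \emph{$k$-graph}, is a cyclic sequence of vertices in which any $k$ consecutive terms form an edge, and no edge arises twice. It is an \emph{Euler tour} if every edge arises. Each occurrence of a vertex accounts for $k$ edges, so a $k$-graph with an Euler tour is \emph{$k$-vertex-divisible}: all its vertex degrees are multiples of $k$.

For $k\ge3$ this condition is far from sufficient, even together with high codegree. Piga and Sanhueza-Matamala~\cite{PS} proved that, among $3$-vertex-divisible $3$-graphs on $n$ vertices, the minimum codegree which forces an Euler tour is $(2/3+o(1))n$. With Lo~\cite{LPS}, they extended the upper bound to every fixed $k$. Both results strengthen a theorem of Glock, Joos, K\"uhn, and Osthus~\cite{GJKO}, whose purpose was to settle the case of the complete $k$-graph $K_n^k$.

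\subsection{Universal cycles}
An Euler tour of $K_n^k$ is called a \emph{universal cycle} for the $k$-subsets of an $n$-set. Here divisibility says that $n$ divides $\binom nk$. Chung, Diaconis, and Graham~\cite{CDG} conjectured that this suffices once $n$ is large in terms of $k$. After work of Jackson~\cite{J} and Hurlbert~\cite{H} on small $k$, the conjecture was proved in~\cite{GJKO}. The proof uses the existence of $F$-designs~\cite{GKLO}, and requires $n$ to be enormous compared with $k$.

Much more is believed to hold. Stevens et al.~\cite{S} showed that there is no universal cycle when $k=n-2$, and Curtis, Hines, Hurlbert, and Moyer~\cite{CHHM} suggested, on the strength of computations by Jackson, that $n\ge k+3$ may be enough. For growing $k$, D\k{e}bski and Lonc~\cite{DL} found tours covering a $1-o(1)$ fraction of $K_n^k$ when $k=o(n)$. We know of no positive result in the literature, even an approximate one, for large $k$ comparable to $n$.

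Our main result solves the problem for all but polylogarithmically many values of $k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $n\ge3$. If $(\log n)^C\le k\le n-(\log n)^C$, then a longest tour in $K_n^k$ has exactly $n\lfloor\binom nk/n\rfloor$ edges.
\end{theorem}

\begin{cor}\label{cor:main}
If $(\log n)^C\le k\le n-(\log n)^C$, then the $k$-subsets of an $n$-set have a universal cycle if and only if $n$ divides $\binom nk$.
\end{cor}

\begin{cor}\label{cor:middle}
For all large $k$, the $k$-subsets of a $(2k+1)$-set have a universal cycle. For every prime $n$, universal cycles exist for all but $O((\log n)^C)$ values of $k$.
\end{cor}

By~\cite{S}, the upper bound on $k$ is best possible up to the polylogarithmic term. The proof uses no results from design theory.

\subsection{Organisation of the paper}
Section~\ref{sec:div} deals with divisibility and with the corollaries. In Section~\ref{sec:main} we state four lemmata and derive Theorem~\ref{thm:main} from them. Section~\ref{sec:tools} collects tools, and the four lemmata are proved in Sections~\ref{sec:vortex}--\ref{sec:abs}. Section~\ref{sec:final} contains open questions.

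\subsection{Notation}
Let $V$ be the vertex set of $K_n^k$, and put
\[d=n-k,\qquad N=\binom nk\le n^{\min\{k,d\}},\qquad \lambda=\lceil\log n\rceil .\]
As $C$ is large, we may assume that $n$ is large and that $\min\{k,d\}$ exceeds any fixed power of $\lambda$ that we need. Implicit constants are absolute and do not depend on $C$.

Vertices are also called \emph{letters}, and \emph{edges} are $k$-subsets of $V$. We write $F+x$ for $F\cup\{x\}$ and $F-x$ for $F\setminus\{x\}$. The \emph{distance} between two edges is $\dist(S,T)=|S\setminus T|$. A ball of radius $r$ contains at most $n^{2r}$ edges.

The \emph{windows} of a word are its sets of $k$ consecutive letters. A \emph{walk} is a word in which any $k+1$ consecutive letters are distinct, and a \emph{trail} is a walk with distinct windows. In a walk, a window does not contain the letter just before it. Hence \emph{windows of a walk at most $k$ steps apart are distinct}. The first and last $k-1$ letters of a word form its \emph{start} and \emph{terminus}, and these are its \emph{ends}. Trails are concatenated by overlapping a terminus with an equal start. Two edge-disjoint tours with a common subword of length $k-1$ can be \emph{spliced} there into one tour.

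For a family $X$ of edges, let $\rho_j(X)$ be the maximum, over $(k-j)$-sets $F$, of the fraction of the $\binom{d+j}j$ edges containing $F$ that lie in $X$. By averaging, $\rho_j(X)$ is non-increasing in $j$. We call $X$ \emph{$s$-sparse} if $\rho_1(X)\le s^{-6}$ and $\rho_s(X)\le e^{-s/4}$.

\section{Divisibility and proof of the corollaries}\label{sec:div}

In a tour, each vertex occurs at most $\lfloor\binom{n-1}{k-1}/k\rfloor=\lfloor N/n\rfloor$ times. This gives the upper bound in Theorem~\ref{thm:main}. The next lemma supplies the edges which our tour will omit.

\begin{lemma}\label{lem:D}
There is a family $D$ of $N-n\lfloor N/n\rfloor$ edges such that $K_n^k\setminus D$ is $k$-vertex-divisible and every $(k-1)$-set lies in at most two edges of $D$.
\end{lemma}
\begin{proof}
Let $a$ be the remainder of $\binom{n-1}{k-1}$ modulo $k$, and let $g=\gcd(n,k)$. Since $na\equiv kN\equiv0\pmod k$, the number $ag/k$ is an integer, and it is less than $g$. Identify $V$ with $\mathbb Z_n$, and take the intervals of length $k$ whose first element lies in one of $ag/k$ fixed classes modulo $g$. Every vertex lies in exactly $a$ of them.
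\end{proof}

Corollary~\ref{cor:main} is immediate from Theorem~\ref{thm:main}. Corollary~\ref{cor:middle} follows since $n$ divides $\binom nk$ whenever $\gcd(n,k)=1$.

\section{Iterative absorption: proof of Theorem~\ref{thm:main}}\label{sec:main}

Like~\cite{PS,LPS}, we use iterative absorption in the sense of Barber, K\"uhn, Lo, and Osthus~\cite{BKLO}. Edges are covered level by level until the leftover lies in a sparse family, for which an absorber was set aside. Two features of large uniformity require changes. A vortex cannot be made of shrinking vertex sets, since there may be only $d$ vertices to spare. Moreover, joining two given ends imposes about $k$ simultaneous constraints, which cannot be met greedily once a constant fraction of the edges is used. We therefore build the vortex from random marks, and we postpone all joins to small reserved cliques.

Fix
\[c=\lambda^3,\quad m=\lambda^8,\quad M=\lambda^{10},\quad q=\lambda^{60},\quad Q=\lambda^{150},\quad \eta=Q^{-20}.\]
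An edge $S$ is \emph{balanced} for a partition $(P_1,\dots,P_m)$ of $V$ if every part satisfies $k/(2m)\le|P_i\cap S|\le2k/m$ and $d/(2m)\le|P_i\setminus S|\le2d/m$. A \emph{vortex} consists of $M$ such partitions, a family $\cA_P$ of subsets of $P$ for each of their parts $P$, and two attributes for each edge: a \emph{home}, which is one of the partitions for which it is balanced, and a \emph{label}, which is \emph{main} or \emph{spare}.

An edge $S$ is \emph{marked} in a part $P$ of its home if $S\cap P\in\cA_P$. Its \emph{level} is the largest $j\ge0$ such that it is marked in $P_1,\dots,P_j$. Let $\cT$ be the family of edges of level $m$.

Fix a partition and a part $P$ of it. For a $(k-1)$-set $F$, the \emph{line} $(F,P)$ consists of the edges $F+w$ with $w\in P\setminus F$ whose home is this partition. Next, let $U$ be a $(k-2)$-set and let $o,o'\in P\setminus U$, possibly equal, be such that the edges $U+o+w$ with $w\in P$ are balanced. Choose a label, and a status (marked or unmarked in $P$). Call $w\in P\setminus(U\cup\{o,o'\})$ \emph{suitable} if $U+o+w$ and $U+o'+w$ both have this home, label and status. The edges $U+o+w$ with $w$ suitable form a \emph{bundle}. Each edge lies in at most $n^4$ bundles.

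\begin{lemma}[Vortex Lemma]\label{lem:vortex}
There is a vortex such that
\begin{enumerate}[\upshape(V1)]
\item main bundles have at least $2d/Q$ edges, and spare bundles at least $2\eta^2d/Q$;
\item every line has at most $\eta d/2$ spare edges;
\item $\rho_1(\cT)\le2M/q$, and $\rho_s(\cT)\le e^{-s/2}$ for $s\in\{\lambda^4,\lambda^7\}$.
\end{enumerate}
\end{lemma}

We fix such a vortex. The reserved cliques are provided by the following lemma.

\begin{lemma}[Gate Lemma]\label{lem:gate}
There are $(k+c)$-sets $\Gamma_1,\dots,\Gamma_p$, called \emph{gates}, each containing an edge called its \emph{centre}, and edge-disjoint trails $\Lambda_1,\dots,\Lambda_{p-1}$, called \emph{links}, such that the following hold.
\begin{enumerate}[\upshape(G1)]
\item Any two centres are at distance more than $\lambda^8$.
\item Every ordering of a spare edge of $\cT$ extends by $\lambda^{10}$ letters to a walk which ends at a centre, and whose windows are spare edges of $\cT$ with the same home.
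\item The start of $\Lambda_i$ lies inside $\Gamma_i$ and its terminus inside $\Gamma_{i+1}$. No window of a link lies in $\cT$ or inside a gate, and every ball of radius $\lambda^4$ contains $O(\lambda^{14})$ such windows.
\item If $e,f,h$ are words of $k-1$ distinct letters of a gate, then some trail inside that gate has start $e$, terminus $h$, and $f$ as a subword.
\end{enumerate}
\end{lemma}

\begin{lemma}[Cover-Down Lemma]\label{lem:cover}
Let $Z$ be a family of edges which contains all edges inside gates, no other edge of $\cT$, and at most one eighth of each bundle. Then there are edge-disjoint trails which avoid $Z$ and cover all edges outside $Z\cup\cT$, such that their ends lie inside pairwise distinct gates.
\end{lemma}

The last lemma gives one structure that absorbs every possible leftover, an \emph{omni-absorber} in the terminology of Delcourt and Postle~\cite{DP}.

\begin{lemma}[Absorbing Lemma]\label{lem:abs}
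Let $X\neq\emptyset$ be $\lambda^4$-sparse. Let $\fB$ be a collection of families of edges, each of size at least $\lambda^{20}$ and contained in a ball of radius $1$, with every edge in at most $n^4$ of them. Then there are a family $A$ disjoint from $X$ and, for each $S\in X$, a word $f_S$ of $k-1$ distinct letters of $S$, such that
\begin{enumerate}[\upshape(A1)]
\item $|A\cap\cB|\le|\cB|/10$ for all $\cB\in\fB$;
\item for every $k$-vertex-divisible $L\subseteq X$, the $k$-graph $A\cup L$ has an Euler tour containing every $f_S$ as a subword.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: Setting the gates and the absorber.}
Take gates and links from Lemma~\ref{lem:gate}. Let $X_0$ consist of $\cT$, the edges inside gates and the windows of the links. For $s\le\lambda^7$, a $(k-s)$-set lies in at most one gate by (G1), and so in at most $\binom{c+s}s$ edges inside gates. With (V3) and (G3), this gives $\rho_1(X_0)\le3M/q$ and $\rho_s(X_0)\le2e^{-s/2}$ for $s=\lambda^4$. In particular $|X_0|<N/n$, so after a random relabelling the family $D$ of Lemma~\ref{lem:D} is disjoint from $X_0$. The family $X=X_0\cup D$ is $\lambda^4$-sparse. Apply Lemma~\ref{lem:abs}, with $\fB$ the collection of bundles, to obtain $A$.

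\emph{Step 2: The cover-down.}
Let $Z$ consist of $A$, $D$, the edges inside gates and the windows of the links. It contains at most $|\cB|/10+O(\lambda^{14})\le|\cB|/8$ edges of each bundle $\cB$. Lemma~\ref{lem:cover} yields trails covering every edge outside $X\cup A$, with ends in distinct gates $\Gamma_{i_1},\dots,\Gamma_{i_{2t}}$, where $i_1<\dots<i_{2t}$. Add the links $\Lambda_i$ with $i_{2j-1}\le i<i_{2j}$ for some $j$. Every gate now contains no end or two ends. In the second case, use (G4) to join the two ends through $f_S$, where $S$ is the centre of the gate. We obtain edge-disjoint tours which avoid $A\cup D$. After reversing some of them, each contains some $f_S$.

\emph{Step 3: Finish.}
Let $L\subseteq X$ consist of the edges outside $A\cup D$ that these tours miss. The tours and $K_n^k\setminus D$ are $k$-vertex-divisible, and so is $A$, by (A2) for the empty family. Hence $L$ is $k$-vertex-divisible. Splicing all the tours into the Euler tour of $A\cup L$ given by (A2), we get an Euler tour of $K_n^k\setminus D$.
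\end{proof}

\section{Useful tools}\label{sec:tools}

\subsection{Probabilistic tools}
We use the Lov\'asz Local Lemma (see~\cite{AS}) in two forms. The first is the general version with weights $2^{|\mathcal E|}\Prob[\mathcal E]$. The second is the symmetric version combined with Chernoff's bound.

\begin{lemma}\label{lem:lll}
Consider finitely many events $\mathcal E$, each determined by $|\mathcal E|$ members of a set of independent variables. Suppose that, for each variable, the sum of $2^{|\mathcal E|}\Prob[\mathcal E]$ over the events involving it is at most $1/2$. Then with positive probability no event occurs.
\end{lemma}

\begin{lemma}\label{lem:chern}
Consider finitely many sums of independent $[0,1]$-valued terms, all determined by a set of independent variables. Suppose that each sum shares variables with at most $\exp(\lambda^{10})$ others. Then there is an outcome in which every sum of mean $\mu$ is at most $2\max\{\mu,\lambda^{11}\}$, and is at least $\mu/2$ if $\mu\ge\lambda^{11}$.
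\end{lemma}

\begin{lemma}\label{lem:mart}
Let $\xi_1,\xi_2,\dots$ be a finite adapted sequence with values in $[0,a]$. Let $\xi$ be its sum, and let $\bar\xi$ be the sum of the conditional expectations of its terms given the past. For every $\mu>0$, each of the events $\{\bar\xi\le\mu,\ \xi\ge4\mu\}$ and $\{\bar\xi\ge\mu,\ \xi\le\mu/4\}$ has probability at most $e^{-\mu/(4a)}$.
\end{lemma}
\begin{proof}
On $[0,1]$ we have $e^x\le1+2x$ and $e^{-x}\le1-x/2$. Hence $e^{(\xi-2\bar\xi)/a}$ and $e^{(\bar\xi/2-\xi)/a}$ have mean at most $1$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:escape}
Let $S=F\cup\{y_1,\dots,y_r\}$ be a random edge, where $F$ is a fixed $(k-r)$-set. Suppose that at least $r/3$ of the $y_i$ are specified, and that each of these takes any given value with probability at most $2/(\lambda r)$, conditioned on the specified letters before it. Then $\Prob[\dist(S,T)\le r/10]\le e^{-r}$ for every edge $T$.
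\end{lemma}
\begin{proof}
The event requires that $|T\setminus F|\le2r$ and that at least $r/5$ specified letters lie in $T\setminus F$. Its probability is thus at most $2^r(4/\lambda)^{r/5}$.
\end{proof}

\subsection{Bridges}
The next lemma turns any ordered edge into any other, while keeping some random letters in every window.

\begin{lemma}\label{lem:bridge}
Let $\tau\in\{\lambda^2,\lambda^5\}$ and $k'\in\{k-2,k\}$. Let $e,f$ be words of $k'$ distinct letters from an alphabet of size $k'+d'$, where $d'\ge\lambda\tau$. There is a random word, called a \emph{bridge}, which begins with $e$ and ends with $f$. Its length is $O(k^2)$ and has any prescribed residue modulo $k-1$. The letters in certain fixed positions are called \emph{tags}, and
\begin{enumerate}[\upshape(B1)]
\item any $k'+\tau$ consecutive letters are distinct;
\item $k'$ consecutive letters lying $i$ steps from the nearer of $e$ and $f$ include at least $\min\{i,\tau\}$ tags;
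\item given all other letters, each tag is uniform on a set of at least $d'/2$ letters;
\item the construction commutes with permutations of the alphabet.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbf y_0$ be the last $k'-\tau$ letters of $e$, and $\mathbf y_{2k}$ the first $k'-\tau$ letters of $f$. Interpolate by words $\mathbf y_j$, each obtained from the previous one by replacing at most one letter with a letter not in it. This can be done with two steps per position: if the desired letter currently stands elsewhere, replace it there with a uniformly random absent letter, and then put it in place. The bridge is
\[e\,\mathbf t_0\,\mathbf y_1\,\mathbf t_1\cdots\mathbf y_{2k-1}\,\mathbf t_{2k-1}\,f,\]
where each $\mathbf t_j$ consists of $2\tau$ or $2\tau+1$ tags. These lengths are chosen to give the prescribed residue. Equal letters outside the tags are at least $k'+\tau$ apart, and we choose the tags uniformly subject to (B1). A tag of $\mathbf t_j$ has to avoid the at most $k'-\tau+1$ letters of $\mathbf y_j$ and $\mathbf y_{j+1}$, and at most $7\tau$ others. This gives (B3), and (B2) and (B4) hold by construction.
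\end{proof}

\section{Vortex Lemma}\label{sec:vortex}

\begin{proof}[Proof of Lemma~\ref{lem:vortex}]
Put $\mu=\min\{k,d\}$. By Chernoff's bound, an edge is unbalanced for a uniformly random partition with probability at most $e^{-\mu/(10m)}$. Since $M=m\lambda^2$ and $N\le n^\mu$, there are $M$ partitions such that every edge is balanced for one of them.

For each part $P$, put each subset of $P$ in $\cA_P$ with probability $1/q$. By Lemma~\ref{lem:chern} we can arrange the following for all $U\subseteq P$ with $|P\setminus U|\ge d/(2m)$. At most a $2/q$ fraction of the sets $U+w$ lie in $\cA_P$. Moreover, for all $o,o'\in P\setminus U$, at least $d/(5mq^2)$ letters $w$ have both $U+o+w$ and $U+o'+w$ in $\cA_P$, and at least as many have neither.

Next, give each edge a uniformly random admissible home, and make it spare with probability $\eta/8$. Since $Q=\lambda^2mq^2M^2$, another application of Lemma~\ref{lem:chern} gives (V1) and (V2).

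The bound on $\rho_1(\cT)$ is now clear. For the rest of (V3), extend a $(k-s)$-set $F$ by $s$ random letters, and fix a partition for which some extension is balanced. Each part has at most $3d/m$ letters outside $F$. So the new letters meet fewer than $s/2$ parts with probability at most $2^s(3s/m)^{s/2}\le e^{-s}$. If they meet at least $s/2$ parts and the extension is balanced, expose last one new letter from each of these parts. The extension is marked in all of them with probability at most $(2/q)^{s/2}$. Hence $\rho_s(\cT)\le M(e^{-s}+(2/q)^{s/2})\le e^{-s/2}$.
\end{proof}

\section{Cover-Down Lemma}\label{sec:cover}

Edges with different homes are covered separately, so we fix a home $(P_1,\dots,P_m)$. An edge is \emph{unused} if it is outside $Z$ and not yet covered. Put
\[R=\lambda^{11},\quad r_0=\lambda^{12},\quad \ell=\lceil e^{\lambda^{14}}\rceil,\quad r=\lambda^{15},\quad r_1=\lambda^{16},\]
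\[E=\lceil10^5\log(4/\eta)\rceil,\quad \gamma=0.8^E/Q,\quad B=\lceil\gamma^{-3}\rceil .\]
Note that $\gamma\le\eta$ and $B\le\lambda^{O(1)}$.

\subsection{Routes to the gates}
An ordered edge is \emph{mixed} if its first $\lambda^{10}$ letters meet all the parts.

\begin{lemma}\label{lem:route}
Every mixed ordering of an edge of level $j$ extends, by at most $2\lambda^{10}$ letters, to a trail whose terminus lies inside a gate, and whose new windows are spare edges outside $Z$ of level at least $j$.
\end{lemma}
\begin{proof}
For $\lambda^{10}$ steps, append a new letter from the part of the letter being dropped, so that the new window is spare, outside $Z$, and marked in that part. This is possible by (V1) with $o=o'$. The level never decreases, and we arrive in $\cT$. Continue by (G2), and stop the whole process as soon as the terminus lies inside a gate. Then no new window lies inside a gate, so none lies in $Z$.
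\end{proof}

We call this extension a \emph{route}. The \emph{tips} of a trail are its first and last windows, each ordered so as to point out of the trail. We will construct trails whose tips are mixed main edges, and add a route to each tip. All tips, over all homes, will be at distance more than $R$ from each other. The routes are then automatically edge-disjoint and lead to distinct gates.

\subsection{Covering by stationary walks}
Random walks were used to build tours in~\cite{GJKO}, and fractional cycle decompositions in~\cite{JK}. The walks below keep the uniform distribution exactly stationary. This lets us control them for $\ell$ steps, even when they are biased towards a given family $Y$. The bias is a signed local correction, similar in spirit to the boosting in~\cite{GKLO}. Say that a line is \emph{near} an edge $T$ if it meets the ball of radius $2r$ around $T$.

\begin{lemma}\label{lem:epoch}
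Let $G$ be a family of edges with our home, such that every line meeting $G$ has at least $\gamma d$ edges of $G$. Let some earlier tips be given, at most $n^3$ in each ball of radius $2r_0$. Suppose we are in one of two cases.
\begin{enumerate}[\upshape(a)]
\item $t=10^{-3}$ and $Y=\emptyset$.
\item $t=Q^{-2}$, $P$ is a part, and $Y$ is a family disjoint from $G$ with our home. Each $S\in Y$ has at least $k/(3m)$ letters $o\in P$ for which the line $(S-o,P)$ is \emph{light}, meaning that it has at most $\eta d$ edges of $Y$. Whenever $U$ is obtained from an edge of $Y$ by deleting two letters of $P$, and $o,o'\in P\setminus U$, at least $1.1d/Q$ letters $w\in P$ satisfy $U+o+w,\,U+o'+w\in G$.
\end{enumerate}
Then there are edge-disjoint trails in $G\cup Y$ which cover at most a $101t$ fraction of the edges of $G$ on each line. Their tips are mixed, lie in $G$, and are at distance more than $R$ from each other and from the earlier tips. Each ball of radius $2r_0$ contains at most $n^2$ of these tips.

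In case {\upshape(a)}, near any edge at most $B$ lines have less than a $t/100$ fraction of their edges of $G$ covered. In case {\upshape(b)}, every ball of radius $r$ contains at most $d/Q^{10}$ uncovered edges of $Y$.
\end{lemma}

\begin{proof}
We choose random trails one at a time, and let $G$ and $Y$ denote the current uncovered parts. Lines keep their initial status as light or not. A line is \emph{saturated} if it has lost at least a $100t$ fraction of its initial edges of $G$, and the edges of $G$ on a saturated line are \emph{blocked}. Our trails will avoid blocked edges, and will have at most $r_1+1$ windows in each ball of radius $3r$. So no line loses more than a $101t$ fraction. In particular, lines meeting $G$ keep at least $\gamma d/2$ edges, and in case (b) at least $d/Q$ letters $w$ always remain.

Each step has \emph{duration} $\theta=\ell/|G|$. Here $\theta\le1/n$, because walks of $r_1$ steps in $G$ from a fixed ordered edge reach at least $(\gamma d/3)^{r_1}/r_1!\ge2^{r_1}$ edges. We stop when the total duration reaches $t$. We \emph{abort} if more than $B$ saturated lines are near some edge, or if some ball of radius $2r_0$ has more than $n^2$ new tips.

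\smallskip\noindent\emph{Step 1: The Markov chain.}
A \emph{double step} is a walk $x_1x_2Uy_1y_2$, where $U$ has $k-2$ letters and $y_i$ lies in the same part as $x_i$. If its three windows lie in $G$, call it \emph{ordinary} and give it weight $1/((g_1-1)(g_2-1))\ge d^{-2}$. Here $g_1$ and $g_2$ count the edges of $G$ on the line through its first two windows and on the line through its last two. The double steps beginning with a given ordered edge of $G$ have total weight $1$, and so do those ending with it.

In case (b) we alter these weights. An ordering $oUo'$ of an edge of $Y$ is \emph{eligible} if $o,o'\in P$ and the lines $(U+o,P)$ and $(U+o',P)$ are light. At least a $1/(10m^2)$ fraction of the orderings of each edge of $Y$ are eligible. For an eligible ordering, consider distinct letters $w',w,u,u',v,v'\in P\setminus(U\cup\{o,o'\})$ such that $U$ forms an edge of $G$ with each of the pairs
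\[ow',\quad w'w,\quad wo',\quad uo,\quad o'u',\quad vw,\quad w'v'.\]
Choosing the letters in the order listed shows that there are at least $(d/Q)^6/2$ choices. Spread a total mass $\kappa=1/(8\eta Q^6)$ evenly over them. For each choice, add its mass to the weights of
\[u\,o\,U\,o'u'\quad\text{and}\quad v\,w\,U\,w'v',\]
and subtract it from the weights of
\[u\,o\,U\,w'v'\quad\text{and}\quad v\,w\,U\,o'u'.\]
This preserves the total weight beginning, or ending, with any ordered edge.

Each choice has mass at most $1/(4\eta d^5)$. An ordinary double step plays each of the last three roles for at most $\eta d\cdot d^3$ choices, by lightness and since $|P\setminus U|\le d$. So its weight is multiplied by a factor in $[1/2,5/4]$. A double step $uoUo'u'$ through $Y$ has weight at most $1/(4\eta d^2)$, and at most $\eta d$ letters $o'$ are possible once $uoU$ is given.

In both cases, the weights define a doubly stochastic Markov chain on the ordered edges of $G$, and they are invariant under reversing words. Given the current state, the second letter $y_2$ of the next double step takes any given value with probability at most $4/(\gamma d)$. Thus Lemma~\ref{lem:escape} applies, forwards and backwards, to the letters added during a stretch of between $r_0$ and $r_1$ steps.

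Run the chain for $\ell$ double steps from the uniform distribution, obtaining a walk with windows $S_0,\dots,S_{2\ell}$. At each even time the ordered window is uniform. At each odd time, an edge of $G$ appears with probability at most $5/(4|G|)$, and an eligible ordering with probability $\kappa/(k!\,|G|)$. Call the walk \emph{good} if
\begin{enumerate}[(i)]
\item windows more than $r_1$ steps apart are at distance more than $10r$;
\item no window is blocked;
\item both tips are mixed and at distance more than $R$ from all earlier tips.
\end{enumerate}
By (i), a good walk is a trail with at most $r_1+1$ windows in each ball of radius $3r$, and its two tips are far apart.

\begin{claim}\label{cl:good}
Let $a\in[\ell/2,3\ell/2]$, where either $a$ is even and $S\in G$, or $a$ is odd and $S\in Y$. Given $S_a=S$, with probability $1-o(1)$ conditions {\upshape(i)} and {\upshape(iii)} hold and no $S_i$ with $i\ne a$ is blocked.
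\end{claim}
\begin{proof}[Proof of the claim]
Given the state or double step at time $a$, the walk continues independently in the two directions. Of two times more than $r_1$ apart, one is reached, moving away from $a$, at least $r_1/2$ steps after both $a$ and the other time have been exposed. Lemma~\ref{lem:escape} for its last $r_1/3$ or so steps shows that (i) fails with probability $O(\ell^2e^{-r_1/3})$.

Next, expose the walk up to $r_0$ or $r_0+1$ steps before a tip. At most $2n^3$ earlier tips lie within distance $2r_0$ of the current window. So the tip comes within distance $R$ of an earlier one with probability at most $2n^3e^{-r_0}$.

The ordering of $S$ has density at most $10m^2$ with respect to a uniform one, and the sequence of parts along the walk has period $k$. Hence a tip fails to be mixed with probability at most $10m^3(1-1/(2m))^{\lambda^{10}}=o(1)$.

It remains to consider blocked windows, say $S_{a+i}$ with $i\ge1$. If $i\le r+2$ and $S_{a+i}$ lies on $(F,P')$, then this line is near $S$, we have $|S\setminus F|\le i+1$, and the $i$th letter of $S$ lies in $S\setminus F$. Summing over these $i$ and over the at most $B$ saturated lines near $S$ gives probability $O(Br^2m^2/k)=o(1)$. If $i>r+2$, expose the walk up to $r$ or $r+1$ steps earlier. At most $B$ saturated lines are near the current window, and the edges of a line are at distance $1$ from each other. By Lemma~\ref{lem:escape}, these $i$ contribute $O(\ell Be^{-r})=o(1)$.
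\end{proof}

By stationarity, for even $a$ the window $S_a$ is blocked with the same probability as $S_{a+2}$, which is $o(1)$. So the walk is good with probability $1-o(1)$. Our next trail is the walk conditioned on being good. Summing over the times in Claim~\ref{cl:good} for the lower bounds, we obtain the following.
\begin{enumerate}[(P1)]
\item Each edge of $G$ is covered with probability at most $6\theta$, and is a tip with probability at most $4\theta/\ell$.
\item Each unblocked edge of $G$ is covered with probability at least $\theta/3$.
\item Each edge of $Y$ is covered with probability at least $\kappa\theta/(30m^2)$.
\end{enumerate}

\smallskip\noindent\emph{Step 2: Concentration.}
The total duration is at most $2t$. By (P1), the conditional expectations of the numbers of new tips in a ball of radius $2r_0$ sum to at most $8tn^{4r_0}/\ell\le1$. By Lemma~\ref{lem:mart} and $N\le2^n$, with probability $1-o(1)$ we do not abort because of tips.

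Now fix $B+1$ lines near some edge, all meeting $G$. There are at most $Nn^{O(rB)}\le e^{2\lambda d}$ such collections. Two lines share at most one edge. Ignoring shared edges, of which each line has at most $B$, give each edge of $G$ on one of these lines the weight $1/g$, where $g\ge\gamma d$ is the initial number of edges of $G$ on that line. Let $\xi$ be the total weight covered. Its increments are at most $(r_1+1)/(\gamma d)$.

If all the lines become saturated, then $\xi\ge99t(B+1)$, whereas $\bar\xi\le12t(B+1)$ by (P1). Suppose instead that the process ends without aborting and that each line loses less than a $t/100$ fraction. Then $\xi<t(B+1)/100$. At all times each line has at most $B$ blocked edges, so (P2) gives $\bar\xi\ge t(B+1)/6$. By Lemma~\ref{lem:mart}, each of these two outcomes has probability at most $\exp(-\Omega(tB\gamma d/r_1))\le e^{-\lambda^2d}$. A union bound shows that with probability $1-o(1)$ we do not abort and the conclusion for case (a) holds.

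For case (b), fix $y=\lceil d/Q^{10}\rceil$ edges of $Y$ in a ball of radius $r$. A trail covers at most $r_1+1$ of them. So, while all are uncovered, (P3) shows that a step covers one of them with probability at least $\kappa\theta y/(60m^2r_1)$. All of them therefore survive a completed process with probability at most
\[\exp\bigl(-\kappa ty/(60m^2r_1)\bigr)\le\exp(-Q^{11}y).\]
There are at most $n^dn^{2ry}$ choices for these edges, and a union bound finishes the proof.
\end{proof}

\subsection{Proof of the Cover-Down Lemma}
\begin{proof}[Proof of Lemma~\ref{lem:cover}]
For $j=0,\dots,m-1$ in turn we cover all unused edges of level $j$, in three steps. Routes are added after each step. At the start of stage $j$ we maintain that each line has lost at most $102jd/Q^2\le d/(10Q)$ main edges of level at least $j$. By (V1) and the hypothesis on $Z$, each main bundle of level at least $j$ then has at least
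\begin{equation}\label{eq:pair}
1.5d/Q-0.2d/Q\ge1.1d/Q
\end{equation}
suitable letters $w$ for which both $U+o+w$ and $U+o'+w$ are unused. Each application of Lemma~\ref{lem:epoch}, and each execution of Step~3, adds at most $n^2$ tips to a ball of radius $2r_0$. There are at most $Mm(E+2)\le n$ of these in all, so the hypothesis on earlier tips always holds.

\emph{Step 1: Thinning.}
Apply Lemma~\ref{lem:epoch}(a) $E$ times to the unused main edges of level exactly $j$. By~\eqref{eq:pair}, lines meeting this family start with at least $d/Q$ of its edges, so they keep at least $0.8^Ed/Q=\gamma d$. Afterwards, all but $EB$ of the lines near any edge have at most $(1-10^{-5})^E(d+1)\le\eta d/2$ unused main edges of level $j$.

\emph{Step 2: Collecting.}
Let $Y$ consist of all unused edges of level $j$, let $G$ consist of the unused main edges of higher level, and let $P=P_{j+1}$. By Step~1 and (V2), each edge of $Y$ lies on at least $k/(2m)-EB\ge k/(3m)$ light lines in $P$. The other hypotheses of Lemma~\ref{lem:epoch}(b) follow from~\eqref{eq:pair}, using bundles marked in $P$ for the last one. We apply it, and at most $d/Q^{10}$ edges of $Y$ remain in each ball of radius $r$.

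\emph{Step 3: The remaining edges.}
Take each remaining $S\in Y$ in turn. Order it so that its first and last letters lie in $P$, and so that, counting from either side, positions $r_0+1,\dots,r_0+\lambda^{10}$ meet all parts. Extend it by $r_0$ letters in each direction. Each new letter is uniform among those which lie in the part of the dropped letter and give an unused edge of $G$.

These trails take at most $(2r_0+1)d/Q^{10}\le d/Q^9$ edges from any line, so by~\eqref{eq:pair} there are always at least $d/Q$ choices. The tips are mixed. By Lemma~\ref{lem:escape}, with positive probability they are at distance more than $R$ from each other and from all earlier tips. Fix such an outcome.

Steps 2 and 3 take at most $102d/Q^2$ main edges of level above $j$ from each line, as required. Apart from routes, spare edges of level $j$ are covered only in Steps 2 and 3 of stage $j$, and all routes added from then on have higher level. Hence the routes are disjoint from the other trails, and the lemma follows.
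\end{proof}

\section{Absorbing Lemma and Gate Lemma}\label{sec:abs}

As in~\cite{PS,LPS}, the absorber is assembled from gadgets that change the ends of trails in a controlled way. We first show how to embed a network of gadgets, and then describe the two networks that we need. Throughout, $\tau\in\{\lambda^2,\lambda^5\}$ and $s=\lambda^2\tau$, and $X\ne\emptyset$ is $s$-sparse. We also fix a vertex $z$.

\subsection{Cells and connections}
A \emph{skeleton} is a list of $O(k)$ words of length between $k-1$ and $2k$, using $k+O(s)$ letters of an abstract alphabet of size $n$. Some words may have two \emph{versions}. A skeleton also has a list of $O(k)$ \emph{ports}, possibly repeated, each of which is a terminus or a reversed start. A port is either \emph{plain}, or \emph{twisted of type $\{x,y\}$}. In the latter case it has $x,y$ in consecutive positions after position $k/3$, and their order is left open. We require that each ball of radius $10s$ accounts for only $O(s)$ windows and ports, where a port is counted if it is contained in an edge of the ball.

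Append to each port a \emph{tail} of $2s$ new letters, using disjoint sets of letters for ports that differ in at most $8s$ elements. Greedy colouring does this with $O(s^2)$ letters. The result is a \emph{cell}. Its windows are those of all versions of its words, together with those created by the tails. The tail windows are distinct from all others, and the last window of a tail is at distance at least $2s$ from all windows outside that tail.

Cells are of two kinds, and are placed in $V$ by random bijections.
\begin{itemize}
\item A \emph{rooted} cell has a distinguished edge, its \emph{root}, with a distinguished letter $o$. The root is disjoint from the tails and within distance $50s$ of all windows, and it is never counted as a window itself. The bijection is uniform subject to mapping the root to some $S\in X$, and $o$ to a letter $o(S)\in S$ fixed in advance. Twisted ports have types $\{o,b\}$ with $b$ in the root. Such a port, and the plain port of the same word, are referred to by the image of $b$, so their types in $V$ are not random.
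\item For a \emph{free} cell, the bijection is uniform subject to prescribed images of at most three letters, which include the types of its twisted ports.
\end{itemize}
A \emph{network} consists of copies of one rooted cell at distinct edges of $X$, at most $n^{O(1)}|X|$ free cells, and a pairing of all ports. Plain ports are paired with plain ones, and twisted ports with twisted ones of the same type.

Paired ports are joined by a \emph{connection}. Let $e$ and $f$ be the ordered last windows of their tails. Following the routing idea of Valiant and Brebner~\cite{VB}, we pass through a uniformly random ordered edge $h$, the \emph{station}. For plain ports, take independent bridges with $k'=k$ from $e$ to $h$, and from $h$ to the reverse of $f$.

For twisted ports of type $\{x,y\}$, condition $h$ to have $x,y$ in its middle positions. Delete $x$ and $y$ from $e,h,f$, and take bridges in $V\setminus\{x,y\}$ with $k'=k-2$. By choosing their lengths modulo $k-1$, we can reinsert $x,y$ to get a walk of the form
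\[\cdots xy\,J_1\,xy\,J_2\,xy\cdots,\]
where each $J_i$ has $k-1$ letters and the pairs in $e,h,f$ keep their positions. We call this a \emph{wire}. Replacing every $xy$ by $yx$ interchanges the windows $J_i+x$ and $J_i+y$, and fixes all its other windows. So \emph{a wire has two states, $xy$ and $yx$, with the same windows}, and its state determines the order of $x,y$ in both ports.

A window of a cell rooted at $S$ is \emph{near} if its distance from $S$ is less than $s$. All other windows of cells and connections are \emph{far}. A rooted cell has $O(s^2)$ near windows.

\begin{lemma}[Embedding Lemma]\label{lem:embed}
There is a choice of letters $o(S)\in S\setminus\{z\}$, for $S\in X$, with the following property. Consider any network, and any collection $\fB$ of families of at least $s^5$ edges each, with every edge in at most $n^4$ of them. Then there is an outcome of the random choices in which
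\begin{enumerate}[\upshape(E1)]
\item all windows are distinct and lie outside $X$;
\item every ball of radius $\tau/20$ contains $O(s^2)$ far windows;
\item at most $|\cB|/20$ near windows lie in each $\cB\in\fB$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use one independent variable for each cell and one random seed for each connection. Each window depends on at most one cell and one seed. Note that $\binom{d+j}j\le2\binom dj$ for $j\le50s$.

\smallskip\noindent\emph{Step 1: Near windows.}
A given near window $f_S$ of the cell at $S$ is uniform among the edges at some distance $j\ge1$ from $S$ that contain $o(S)$, or among those that do not. So it takes each value with probability at most $1/d$, and it lies in $X$ with probability at most $2\rho_j(X)\le2s^{-6}$. If $o(S)$ were uniform in $S$, then $f_S$ would be uniform at distance $j$ from $S$. Hence, choosing each $o(S)$ uniformly in $S\setminus\{z\}$, the sum $\sum_{S\in X}\Prob[f_S=T\mid o(S)]$ has mean at most $4s^{-6}$ for each edge $T$. Apply Lemma~\ref{lem:chern} to these sums multiplied by $d$, for all $T$, all $j<s$ and both kinds of window. We obtain letters $o(S)$ such that always
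\begin{equation}\label{eq:near}
\sum_{S\in X}\Prob[f_S=T]\le8s^{-6}.
\end{equation}

\smallskip\noindent\emph{Step 2: Far windows.}
Call a stochastic matrix indexed by edges \emph{radial} if its entries depend only on distance. Radial matrices are symmetric and commute with each other. We claim that each window $f$ can be assigned an owner $S\in X$, with $n^{O(1)}$ windows per owner, so that
\begin{equation}\label{eq:radial}
\Prob[f=T]\le n^{O(1)}\sum_KK(S,T),
\end{equation}
where $K$ runs over a fixed list of $n^{O(1)}$ radial matrices. For far windows we can use a list whose members satisfy $K\mathbf 1_X\le2e^{-s/4}$ everywhere.

Indeed, dropping the constraints on $o$ and on the prescribed letters costs a factor $n^{O(1)}$. Then, by (B4), the windows of a free cell and of the bridges attached to it are uniform. We share these among the owners, and use $|X|/N\le\rho_s(X)$. The windows of the cell at $S$ and of its bridges are owned by $S$, and have law $K(S,\cdot)$ with $K$ radial. A far window of this cell is uniform at a distance $j\in[s,50s]$ from $S$, so $K\mathbf 1_X\le2\rho_s(X)$.

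A window of an attached bridge depends on the cell only through the ordered edge $e$, which has $j\in[2s,50s]$ letters outside $S$. Suppose that $S$ were a uniformly random edge. Given $e$ and the bridge, $S$ would then consist of $k-j$ specified letters of $e$ and $j$ uniformly random letters outside $e$. So it would lie in $X$ with probability at most $2\rho_s(X)$, which again says that $K\mathbf 1_X\le2\rho_s(X)$. This proves the claim.

Let $H$ be the $0/1$ matrix recording which edges are at distance at most $3\tau$. It commutes with radial matrices, and its row sums are at most $n^{6\tau}$. Fix a window $f$. Let $f'$ range over the edges of $X$ and the windows sharing no variable with $f$, subject to $f$ or $f'$ being far. By~\eqref{eq:radial}, the sum below is at most $n^{O(1)}$ times an entry of some $KHK'\mathbf 1_X$. Here $K$ or $K'$ comes from the list for far windows, and we may apply that matrix first. Thus
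\begin{equation}\label{eq:far}
\sum_{f'}\Prob[\dist(f,f')\le3\tau]\le n^{O(1)+6\tau}e^{-s/4}\le e^{-\tau}.
\end{equation}

\smallskip\noindent\emph{Step 3: Windows sharing a variable.}
A window of a bridge is \emph{deep} if it contains at least $\tau$ tags. Otherwise it is at most $\tau+2$ steps from a station or from the last window of a tail, and we count it as part of the corresponding \emph{extended} station or cell. Two windows are \emph{related} if they are in the same extended cell or station, or are fewer than $\tau$ steps apart on one bridge.

Related windows are always distinct. This follows from the separation of the tails, since $2\tau+4<2s$, and from the fact that a connection together with its tails is a walk. Moreover, an extended cell or station has $O(s^2)$ windows in each ball of radius $\tau$.

Let $f$ and $f'$ be unrelated windows that share a variable. We claim that
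\begin{equation}\label{eq:dep}
\Prob[\dist(f,f')\le\tau/10]\le e^{-\tau}.
\end{equation}
If they occupy overlapping positions on one bridge, then their distance is at least $\tau-4$ by (B1). Otherwise, if one of them is deep, condition on everything except $\tau$ of its tags, and apply (B3) and Lemma~\ref{lem:escape}. If neither is deep, then they are within distance $\tau+2$ of windows of two different cells or stations. Those two windows are independent, and at least one is far, so~\eqref{eq:far} applies.

\smallskip\noindent\emph{Step 4: The Local Lemma.}
We forbid three kinds of event.
\begin{enumerate}[(i)]
\item A near window lies in $X$, or equals a near window of another cell.
\item A far window is within distance $\tau/10$ of an unrelated window or of an edge of $X$.
\item For some $\cB\in\fB$, each of $j=\lceil|\cB|/(20a)\rceil$ given rooted cells has a near window in $\cB$. Here $a=O(s^2)$ bounds the number of near windows of a cell.
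\end{enumerate}
Fix a variable. By~\eqref{eq:near}, events of kind (i) contribute $O(s^{-2})$ to the sum in Lemma~\ref{lem:lll}. The variable affects $n^{O(1)}$ windows, and each of these shares a variable with $n^{O(1)}$ others. So~\eqref{eq:far} and~\eqref{eq:dep} show that kind (ii) contributes $n^{O(1)}e^{-\tau}=o(1)$.

For kind (iii), the expected number $\mu$ of cells with a near window in $\cB$ is at most $8as^{-6}|\cB|\le j/100$, and $j\ge\lambda^2$. Thus $2^j\mu^{j-1}/(j-1)!\le2^{-\lambda^2}$. A cell meets at most $an^4$ members of $\fB$ in its near windows, so kind (iii) contributes at most $an^42^{-\lambda^2}=o(1)$.

By Lemma~\ref{lem:lll}, all these events can be avoided. Then (E1) and (E3) hold. The far windows in a ball of radius $\tau/20$ are pairwise related, which gives (E2).
\end{proof}

\subsection{Proof of the Gate Lemma}
\begin{proof}[Proof of Lemma~\ref{lem:gate}]
Select each edge independently with probability $\pi=n^{-3\lambda^8}$. A selected edge becomes a centre if no other selected edge is within distance $\lambda^8$, so (G1) holds. Enlarge each centre arbitrarily to a gate.

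Let $u=\lambda^{10}$. By (V1), the walks of $u$ steps through spare edges of $\cT$ from a given ordered spare edge of $\cT$ reach at least $(\eta^2d/Q)^u/u!\ge2^u$ edges. Among these are $2^un^{-4\lambda^8}$ at pairwise distance more than $2\lambda^8$. They become centres independently, each with probability at least $\pi/2$. So none does with probability at most $e^{-n^2}$, and a union bound gives an outcome satisfying (G2).

For (G3), take $\tau=\lambda^5$ and $s=\lambda^7$. Let $X$ consist of $\cT$ and the edges inside gates; it is $s$-sparse by (V3) and (G1). At each centre put the rooted cell whose skeleton is one word of $k-1$ letters of the root, with its two plain ports. Pair the terminus at each gate with the start at the next, cyclically, and apply Lemma~\ref{lem:embed}. The connections with their tails, except the last, are the links. By (G1), a ball of radius $\lambda^4$ contains near windows of at most one cell, so (G3) follows from (E1) and (E2).

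For (G4), apply Lemma~\ref{lem:bridge} inside the gate with $\tau=\lambda^2$, $k'=k$ and $d'=c$. Prepend a letter to $e$ and append one to $f$, take a bridge between the two words, and delete these two letters again. Do the same independently for $f$ and $h$, and concatenate along $f$. Windows with overlapping positions on one bridge are distinct. Consider any other two windows, and suppose that the one with more tags has at least $i$ of them, where $i\le\tau$. By (B3) they coincide with probability at most $(2i/c)^i$. For each $i<\tau$ there are $O(i)$ pairs in which the larger number of tags is exactly $i$, and there are $O(k^4)$ pairs in all. The expected number of coincidences is therefore $o(1)$.
\end{proof}

\subsection{Gadgets}
From now on $\tau=\lambda^2$ and $s=\lambda^4$. A \emph{switch} on a word $F$ of $k-1$ letters, of type $\{x,y\}$, has the two versions $Fxy$ and $Fyx$. Its reversed start is a plain port, and its terminus is a twisted port. Both versions have the same second window. The switch is \emph{set to $x$} if its first window is $F+x$. Two switches joined by a wire necessarily have opposite settings.

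Take distinct letters $b_1,\dots,b_{k-1},a_1,\dots,a_{30s}$, and put $a_i=b_{k-i+30s}$ for $30s<i\le k-1$. Let $\mathbf a=a_{k-1}\cdots a_1$ and $\mathbf b=b_1\cdots b_{k-1}$, and let
\[F_i=\{a_1,\dots,a_i,b_1,\dots,b_{k-1-i}\}\qquad(0\le i\le k-1).\]
The sets $F_i$ and $F_j$ differ in at least $\min\{|i-j|,30s\}$ elements, and $F_i$ differs from $F_0$ in at most $30s$. So the skeletons below satisfy our requirements. We order each $F_i$ beginning with $a_1$, except that $F_1$ in an inserter and $F_0$ in a sink begin with $b_1$. This makes the second windows of the switches distinct from each other, from the other windows, and from the root.

\smallskip\noindent\emph{Inserter.}
This is our rooted cell, with root $S=\{o,b_1,\dots,b_{k-1}\}$. Its main word has two plain ports and the versions $\mathbf a\mathbf b$ (\emph{off}) and $\mathbf a\,o\,\mathbf b$ (\emph{on}). For $1\le i\le k-1$ it has a switch on $F_i$ of type $\{o,b_{k-i}\}$. When off, the main word covers the edges $F_i+b_{k-i}$, and we set all switches to $o$. When on, it covers $S$ and the edges $F_i+o$, and we set each switch to $b_{k-i}$. Either way every window is covered once, and $S$ is covered exactly when the inserter is on.

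\smallskip\noindent\emph{Sink for $v$.}
The main word has two plain ports and the versions $\mathbf a\,v\,\mathbf b$ and $\mathbf a\,z\,\mathbf b$. For $0\le i\le k-1$ there is a switch on $F_i$ of type $\{v,z\}$. If all $k$ switches have the same setting, then one version of the main word covers exactly the remaining windows.

\smallskip\noindent\emph{Triangle for $o,b$.}
There are three switches on one word, of types $\{o,b\}$, $\{b,z\}$ and $\{z,o\}$. Each of the settings $(b,z,o)$ and $(o,b,z)$ covers every window once.

\smallskip\noindent\emph{Dummy for $v$.}
This is one switch of type $\{v,z\}$, with only one version retained.

\smallskip\noindent\emph{Crossing for $v$.}
Take a word $H$ of $k-1$ distinct letters with $vz$ in the middle, and let $H'$ be the same word with $zv$ instead. Each of $H$ and $H'$ has its two plain ports. In addition there are two \emph{incoming} twisted ports at the reversed start, and two \emph{outgoing} twisted ports at the terminus. A wire attached to one of these ends, or begins, with $H$ in state $vz$ and with $H'$ in state $zv$. The crossing is \emph{balanced} if equally many incoming and outgoing wires are in state $vz$.

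\subsection{Proof of the Absorbing Lemma}
\begin{proof}[Proof of Lemma~\ref{lem:abs}]
Take the letters $o(S)\ne z$ from Lemma~\ref{lem:embed}, and put an inserter at every $S\in X$. Given a $k$-vertex-divisible $L\subseteq X$, we will turn on exactly the inserters at edges of $L$. The network itself does not depend on $L$.

\emph{Step 1: Inputs.}
For each $S\in X$ and $b\in S\setminus\{o(S),z\}$, wire the inserter's switch of type $\{o(S),b\}$ to the first switch of a new triangle for $o(S),b$. The triangle then has settings $(b,z,o(S))$ if $S\notin L$, and $(o(S),b,z)$ if $S\in L$. Each switch not yet wired has type $\{v,z\}$ for some $v\ne z$, and we call it an \emph{input for $v$}. The number of inputs for $v$ which are set to $v$ is
\[|\{S\in L: v\in S-o(S)\}|+(k-1)\,|\{S\in X\setminus L: o(S)=v\}|.\]
Modulo $k$, this equals $\deg_L(v)-|\{S\in X:o(S)=v\}|$, and so does not depend on $L$. Add fewer than $3k$ dummies as further inputs for $v$, so that for every $L$ the number set to $v$ is a multiple of $k$, and the total number of inputs for $v$ is a positive multiple of $k$.

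\emph{Step 2: Counting modulo $k$.}
Fix $v\neq z$, and split its inputs into batches of $k$, arranged cyclically. For each batch, take $2k$ parallel lanes of wires and join neighbouring lanes by $O(k^2)$ crossings, arranged as in bubble sort. A balanced crossing can keep or exchange the states of its two lanes. So any pattern of states entering the lanes can leave as any pattern with the same number of states $vz$, with all crossings balanced.

The lanes are entered by the $k$ inputs of the batch and by $k$ \emph{carry} wires from the previous batch. They are left by $k$ carry wires to the next batch and by $k$ wires to the switches of a new sink for $v$.

Let $\alpha_i$ be the number of inputs in batch $i$ that are set to $v$; their wires are in state $vz$. Let $\beta_i\in\{0,\dots,k-1\}$ be the remainder of $\alpha_1+\dots+\alpha_i$ modulo $k$. Put exactly $\beta_i$ of the carry wires leaving batch $i$ in state $vz$. This is consistent around the cycle, since the last remainder is $0$. Also $\alpha_i+\beta_{i-1}-\beta_i\in\{0,k\}$. So all crossings can be balanced with the $k$ wires to each sink in one common state, as the sink requires.

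\emph{Step 3: Plain ports.}
Inputs and switches of sinks are equally numerous, and we pair their plain ports by any bijection. The remaining plain ports are the ends of the following trails: the main words of inserters and sinks, the words $H$ and $H'$ of the crossings, and the trails formed by an inserter's switch, a wire and a triangle's switch. These ends do not depend on $L$. Chain these trails cyclically, in their forward direction, by plain connections. We call the result the \emph{backbone}.

\emph{Step 4: Finish.}
Apply Lemma~\ref{lem:embed} to this network and $\fB$, and let $A$ be the family of all windows. Then $A$ is disjoint from $X$ by (E1), and (A1) follows from (E2) and (E3).

For each $L$, the versions and states chosen above cover every edge of $A\cup L$ exactly once. The backbone is a tour. It contains the word $\mathbf b$ of the inserter at $S$, which we take as $f_S$. All other edges lie on trails which start and terminate at words $H$ or $H'$ of crossings. Each such trail is either one wire, or runs from a crossing through a switch of a sink, a plain connection and an input to a crossing. As all crossings are balanced, each word $H$ or $H'$ is the start of as many of these trails as it is the terminus of. The trails therefore concatenate into tours. Each of these tours shares a word $H$ or $H'$ with the backbone, and splicing them in gives (A2).
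\end{proof}

\section{Final remarks}\label{sec:final}

Theorem~\ref{thm:main} leaves out two polylogarithmic ranges of $k$. For $k<(\log n)^C$, our proof does not apply as it stands, because it needs $k$ to exceed the radii of the balls involved. When $k$ is fixed, the result is contained in~\cite{GJKO}.

At the other extreme, we need $n-k\ge(\log n)^C$ for the concentration estimates and to leave room for the gates. We have not tried to optimise $C$. The suggestion of~\cite{CHHM} that $n\ge k+3$ suffices remains open, and so does the following weaker form.

\begin{quest}
Is there a constant $d_0$ such that universal cycles exist whenever $n\ge k+d_0$ and $n$ divides $\binom nk$?
\end{quest}

Finally, our bridges and gates use that the host is complete. It would be interesting to know whether the codegree theorems of~\cite{PS,LPS} also survive for large $k$.

\begin{quest}
Is there $\delta<1$ such that, for $n$ and $k$ as in Theorem~\ref{thm:main}, every $k$-vertex-divisible $k$-graph on $n$ vertices with minimum codegree at least $\delta(n-k+1)$ has an Euler tour?
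\end{quest}

\begin{thebibliography}{99}\small
\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo, and D. Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.
\bibitem{CDG} F. Chung, P. Diaconis, and R. Graham, Universal cycles for combinatorial structures, \emph{Discrete Math.} 110 (1992), 43--59.
\bibitem{CHHM} D. Curtis, T. Hines, G. Hurlbert, and T. Moyer, Near-universal cycles for subsets exist, \emph{SIAM J. Discrete Math.} 23 (2009), 1441--1449.
\bibitem{DL} M. D\k{e}bski and Z. Lonc, Universal cycle packings and coverings for $k$-subsets of an $n$-set, \emph{Graphs Combin.} 32 (2016), 2323--2337.
\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.
\bibitem{GJKO} S. Glock, F. Joos, D. K\"uhn, and D. Osthus, Euler tours in hypergraphs, \emph{Combinatorica} 40 (2020), 679--690.
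\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo, and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023), no. 1406.
\bibitem{H} G. Hurlbert, On universal cycles for $k$-subsets of an $n$-set, \emph{SIAM J. Discrete Math.} 7 (1994), 598--604.
\bibitem{J} B. W. Jackson, Universal cycles of $k$-subsets and $k$-permutations, \emph{Discrete Math.} 117 (1993), 141--150.
\bibitem{JK} F. Joos and M. K\"uhn, Fractional cycle decompositions in hypergraphs, \emph{Random Structures Algorithms} 61 (2022), 425--443.
\bibitem{LPS} A. Lo, S. Piga, and N. Sanhueza-Matamala, Cycle decompositions in $k$-uniform hypergraphs, \emph{J. Combin. Theory Ser. B} 167 (2024), 55--103.
\bibitem{PS} S. Piga and N. Sanhueza-Matamala, Cycle decompositions in $3$-uniform hypergraphs, \emph{Combinatorica} 43 (2023), 1--36.
\bibitem{S} B. Stevens, P. Buskell, P. Ecimovic, C. Ivanescu, A. M. Malik, A. Savu, T. S. Vassilev, H. Verrall, B. Yang, and Z. Zhao, Solution of an outstanding conjecture: the non-existence of universal cycles with $k=n-2$, \emph{Discrete Math.} 258 (2002), 193--204.
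\bibitem{VB} L. G. Valiant and G. J. Brebner, Universal schemes for parallel communication, \emph{Proc. 13th ACM Symposium on Theory of Computing} (1981), 263--277.
\end{thebibliography}
\end{document}
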